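\documentclass[a4paper,12pt,reqno]{amsart}
\usepackage{amssymb,amsmath,hyperref}
\usepackage[margin=1.2in]{geometry}
\numberwithin{equation}{section}
\newcommand\ZZ{\mathbb{Z}}
\newcommand\NN{\mathbb{N}}
\newcommand\QQ{\mathbb{Q}}
\newcommand\RR{\mathbb{R}}
\newcommand\FF{\mathbb{F}}
\newcommand{\sU}{\mathcal{U}}
\newcommand{\sF}{\mathcal{F}}
\newcommand{\sT}{\mathcal{T}}
\newcommand{\sS}{\mathcal{S}}
\newcommand{\sK}{\mathcal{K}}
\newcommand{\sC}{\mathcal{C}}
\newcommand{\sN}{\mathcal{N}}
\newcommand{\fS}{\mathfrak{S}}
\newcommand{\ba}{\mathbf{a}}
\newcommand{\bb}{\mathbf{b}}
\newcommand{\bh}{\mathbf{h}}
\newcommand{\bj}{\mathbf{j}}
\newcommand{\bk}{\mathbf{k}}
\newcommand{\bs}{\mathbf{s}}
\newcommand{\bt}{\mathbf{t}}
\newcommand{\bu}{\mathbf{u}}
\newcommand{\bv}{\mathbf{v}}
\newcommand{\bxi}{\boldsymbol{\xi}}
\newcommand{\EE}{\mathbf{E}}
\newcommand{\ve}{\varepsilon}
\newcommand{\la}{\lessapprox}
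\newtheorem{lemma}{Lemma}[section]
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{corollary}[lemma]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[lemma]{Remark}

\begin{document}
\title[Integral points on Markoff-type surfaces]{The Hardy--Littlewood constant for almost all cubic surfaces of Markoff type}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We count the integral points of bounded height on almost all cubic surfaces of Markoff type, uniformly in the height. The leading constant is asymptotic to the product of local densities, and the class numbers satisfy an asymptotic mass formula.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}
Attached to $\bt=(\ba,m)=(a_1,a_2,a_3,m)\in\ZZ^4$ is the affine cubic surface
\begin{equation}\label{def:U}
U_\bt:\quad u_1^2+u_2^2+u_3^2-u_1u_2u_3=a_1u_1+a_2u_2+a_3u_3+m.
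\end{equation}
Write $\sU_\bt$ for the corresponding scheme over $\ZZ$. Taking $\ba=0$ gives the Markoff surfaces studied by Ghosh and Sarnak \cite{GS22}, Loughran and Mitankin \cite{LM21}, and Colliot-Th\'el\`ene, Wei and Xu \cite{CTWX20}. We are interested in
$$N_\bt(B)=\#\{\bu\in\sU_\bt(\ZZ):|\bu|\le B\},\qquad |\bu|=\max_i|u_i|.$$
The smooth members of the family are log K3 surfaces, and for these the circle method suggests that
\begin{equation}\label{eqn:HL}
N_\bt(B)\sim 6\,\fS(\bt)(\log B)^2,\qquad \fS(\bt)=\prod_p\sigma_p(\bt),\qquad
\sigma_p(\bt)=\lim_{k\to\infty}\frac{\#\sU_\bt(\ZZ/p^k\ZZ)}{p^{2k}},
\end{equation}
provided that the product, taken in increasing order of $p$, converges. The factor $6(\log B)^2$ is the real density. This is a case of the heuristic of Browning and Wilsch \cite[\S\S2--3]{BW24}, which extends Heath-Brown's conjecture on sums of three cubes \cite{HB92}.

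For an individual surface \eqref{eqn:HL} can be false, and the Brauer group does not repair it: infinitely many Markoff surfaces fail the integral Hasse principle without a Brauer--Manin obstruction \cite[Thm.~1.5]{LM21}. Asymptotic formulae $c(\log B)^2$ are known for various surfaces of this shape \cite{Zag82,BU04,GMR19}, but there $c$ is built from the integral points themselves. Browning and Wilsch tested the constants of \cite{Zag82,BU04} against their heuristic and could not account for them, even after allowing for failures of strong approximation.

We show that the local densities do govern the constant for almost all surfaces. Throughout, $\sF$ is either the full family $\ZZ^4$, or the family $\{(a,0,0,m)\}$ obtained by adding a single parameter to the Markoff surfaces. Put
$$\sF(H)=\{\bt\in\sF: |a_1|,|a_2|,|a_3|\le H,\ |m|\le H^2\}.$$
A statement holds for \emph{almost all} $\bt\in\sF(H)$ if the proportion of exceptions tends to $0$ as $H\to\infty$.

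\begin{theorem}\label{thm:constant}
Let $\ve>0$. For almost all $\bt\in\sF(H)$ the product $\fS(\bt)$ converges, the limit $c(\bt)=\lim_{B\to\infty}N_\bt(B)/(\log B)^2$ exists, and
$$|c(\bt)-6\,\fS(\bt)|\le\ve\,\fS(\bt).$$
\end{theorem}

We know of no earlier result relating the constant to local densities for surfaces of this kind. Note the order of the limits: the surface is fixed as $B\to\infty$. Averaging over the coefficients by itself, as in \cite{BLS23}, counts points whose height is bounded in terms of $H$.

Theorem \ref{thm:constant} comes from a formula which holds at all heights and in residue classes. For $\bb\in(\ZZ/n\ZZ)^3$, define $N_\bt(B;\bb)$ by imposing $\bu\equiv\bb\bmod n$. Define $\sigma_p(\bt;\bb)$ and $\fS(\bt;\bb)$ by imposing $\bu\equiv\bb\bmod p^{v_p(n)}$ in \eqref{eqn:HL}. Let
$$V(L)=\begin{cases}0,&0\le L\le 2/3,\\ 2(3L-2)^2,&2/3\le L\le1,\\ 6L^2-4,&L\ge1.\end{cases}$$

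\begin{theorem}\label{thm:uniform}
Let $\ve>0$ and $n\in\NN$. For almost all $\bt\in\sF(H)$ we have
$$\left|N_\bt(B;\bb)-\fS(\bt;\bb)\,V\!\left(\frac{\log B}{\log H}\right)(\log H)^2\right|\le\ve\,\fS(\bt;\bb)(\log BH)^2$$
simultaneously for all $B\ge1$ and all $\bb\in(\ZZ/n\ZZ)^3$.
\end{theorem}

The three Vieta involutions act on $\sU_\bt(\ZZ)$, and the \emph{class number} $h(\bt)$ is the number of orbits of the group which they generate. For Markoff surfaces the class number is studied on average in \cite{GS22}. We obtain its size for almost every member of $\sF$, in a form which recalls Siegel's mass formula.

\begin{theorem}\label{thm:class}
Let $\ve>0$. For almost all $\bt\in\sF(H)$ we have
$$\left|h(\bt)-\tfrac12\fS(\bt)(\log|m|)^2\right|\le\ve\,\fS(\bt)(\log|m|)^2.$$
\end{theorem}

A positive proportion of the surfaces are everywhere locally soluble (Remark \ref{rem:local}), and for these we have the following local-global principle.

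\begin{corollary}\label{cor:HP}
Let $\ve>0$ and $n\in\NN$. For almost all $\bt\in\sF(H)$, every element of $\prod_p\sU_\bt(\ZZ_p)$ is congruent modulo $n$ to an integral point of height at most $H^{2/3+\ve}$. In particular, almost all $\sU_\bt$ satisfy the integral Hasse principle.
\end{corollary}

The exponent $2/3$ is sharp, and one cannot in general take all $n$ at once (Remark \ref{rem:SA}).

The proofs have two parts. The points of height larger than $100H$ form trees, along which the logarithms of the coordinates follow Euclid's algorithm; this is the method of Zagier \cite{Zag82}. It reduces everything to the finitely many smaller points, which in logarithmic coordinates lie near a triangle $\sT$. Our main task is to show that they equidistribute in the \emph{whole} of $\sT$. An unfolding identity, an elementary analogue of Mirzakhani's integration over moduli space \cite{Mir08}, then produces the constant $6$.

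For the equidistribution we bound a variance, following Ghosh and Sarnak, who proved in this way that almost all Markoff surfaces satisfy the integral Hasse principle. They also indicate that their existence argument extends to other cubics with reducible leading form. Mishra \cite{Mis24} reduced the number of exceptions with $|m|\le M$ to $O_\ve(M/(\log M)^{2-\ve})$. Both papers need one coordinate to be small, respectively a power of $\log M$ and a small power of $M$. They therefore see only the corners of $\sT$, which is enough to find points but not to determine the constant. We reach all of $\sT$ by using $a_1$ to separate the fibres of a conic bundle, and then proving a mean value estimate for the resulting binary quadratic Weyl sums.

This use of $a_1$ is essential to our argument, and we do not prove the theorems for the one-parameter family $\ba=0$. There the variance at the centre of $\sT$ involves a cubic equation in six variables of equal size, as it does for sums of three cubes. We also give no rate of decay for the exceptional sets.

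In \S\ref{sec:geometry} we describe the conic bundle and the trees. The singular series is treated in \S\ref{sec:series} and the variance in \S\ref{sec:circle}. These are combined in \S\ref{sec:count} to prove the results stated above.

\subsubsection*{Notation}
We give $\sF(H)$ the uniform probability measure, with expectation $\EE$. Convergence in probability and the symbol $o(1)$ refer to $H\to\infty$. We write $e(x)=e^{2\pi ix}$, and $\|x\|$ for the distance from $x$ to $\ZZ$. We put
$$f_\ba(\bu)=u_1^2+u_2^2+u_3^2-u_1u_2u_3-\ba\cdot\bu.$$
When $i,j,k$ index the coordinates of $\bu$, it is understood that $\{i,j,k\}=\{1,2,3\}$ and $i<j$.

\section{Geometry of the surfaces}\label{sec:geometry}

\subsection{The conic bundle}
Consider the fibre $u_2=y$, and let
$$\Delta_\bt(y)=(y^2-4)(y^2-a_2y-m)+a_1^2+a_1a_3y+a_3^2.$$
If $y^2-4$ is invertible, then completing the square gives
\begin{equation}\label{eqn:conic}
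f_\ba(\bu)-m=x^2-yxz+z^2+\frac{\Delta_\bt(y)}{y^2-4},
\end{equation}
where $x=u_1+(2a_1+a_3y)/(y^2-4)$ and $z=u_3+(2a_3+a_1y)/(y^2-4)$. If $y=\pm2$, then with $s=u_1\mp u_3$ we have
\begin{equation}\label{eqn:parabola}
f_\ba(\bu)-m=s^2-a_1s-(a_3\pm a_1)u_3-(m\pm2a_2-4).
\end{equation}
Permuting the indices gives similar formulae for the other two coordinates.

We have $\Delta_\bt(\pm2)=(a_1\pm a_3)^2$. Hence
\begin{equation}\label{eqn:octic}
F_\bt(\zeta):=\zeta^4\Delta_\bt(\zeta+\zeta^{-1})=F_{(\ba,0)}(\zeta)-m\zeta^2(\zeta^2-1)^2
\end{equation}
is linear in $m$, with coprime coefficients if $a_1\ne\pm a_3$. So when $m$ is an indeterminate, $F_\bt$ and $\Delta_\bt$ are irreducible over $K(m)$ for any field $K$ containing $\ba$ in which $a_1\neq\pm a_3$. In particular
$$D(\bt)=(a_1^2-a_3^2)\operatorname{disc}\Delta_\bt$$
does not vanish identically on $\sF$. For an odd prime $p$ put
$$\lambda_\bt(p)=\sum_{y\in\FF_p,\ \Delta_\bt(y)=0}\left(\frac{y^2-4}{p}\right),\qquad\text{so that }|\lambda_\bt(p)|\le4.$$

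\begin{lemma}\label{lem:smooth}
The surface \eqref{def:U} is smooth over any field in which $2D(\bt)\neq0$. If $p\nmid2D(\bt)$ then $\sigma_p(\bt)=1+\lambda_\bt(p)/p+1/p^2$.
\end{lemma}
\begin{proof}
By \eqref{eqn:parabola} the fibres over $\pm2$ are smooth and isomorphic to $\mathbb{A}^1$. By \eqref{eqn:conic} a singular point of the surface on another fibre would give a double root of $\Delta_\bt$. Now let $y\in\FF_p\setminus\{\pm2\}$, and let $\chi(y)$ be the Legendre symbol of $y^2-4$. The fibre has $p-\chi(y)$ points if $\Delta_\bt(y)\ne0$, and $p+(p-1)\chi(y)$ points otherwise. As $\sum_y\chi(y)=-1$, the total is $p^2+\lambda_\bt(p)p+1$. Hensel's lemma completes the proof.
\end{proof}

\begin{remark}\label{rem:local}
For $p\ge7$ some $y\in\FF_p\setminus\{\pm2\}$ is not a root of $\Delta_\bt$, so $\sU_\bt(\ZZ_p)\ne\emptyset$. Solubility at $2$, $3$ and $5$ holds on a non-empty open set of parameters. Thus a positive proportion of the surfaces are everywhere locally soluble.
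\end{remark}

Slightly strengthening a notion from \cite{GS22}, we call $\bt$ \emph{generic} if all coordinates of all points of $\sU_\bt(\ZZ)$ have absolute value at least $100$.

\begin{lemma}\label{lem:generic}
Almost all $\bt\in\sF(H)$ are generic.
\end{lemma}
\begin{proof}
Fix $k$ and $y\in\ZZ$. We show that the fibre $u_k=y$ almost never has an integral point. If $y\ne\pm2$ then $y^2-4$ is not a square. Let $p$ be an odd prime at which it is a non-residue. By \eqref{eqn:conic} the fibre equates an unramified norm form with $m-m_0$, where $m_0\in\ZZ_p$ depends only on $\ba$ and $y$. This is insoluble when $v_p(m-m_0)=1$.

If $y=\pm2$, let $p$ be any odd prime. By \eqref{eqn:parabola} the fibre is insoluble when $p\mid a_j\pm a_i$ and $a_i^2+4(m\pm2a_k-4)$ is a non-residue modulo $p$.

In both cases we have excluded a proportion $\gg1/p$ of $\sF$ modulo $p^2$, for a set of primes with $\sum1/p=\infty$. The result follows from the Chinese remainder theorem.
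\end{proof}

\subsection{Reduction theory}
Let $\bt\in\sF(H)$ be generic and put $R=100H$. We call $\bu\in\sU_\bt(\ZZ)$ \emph{inner} if $|\bu|\le R$, and \emph{outer} otherwise. The Vieta involution $\tau_k$ replaces $u_k$ by $u_iu_j+a_k-u_k$ and preserves $f_\ba$.

\begin{lemma}\label{lem:descent}
Let $\bu$ be outer, with $|\bu|=|u_k|$.
\begin{enumerate}
\item We have $|u_i|,|u_j|\le|u_k|/30$ and $0.9\le u_iu_j/u_k\le1.1$.
\item The new coordinate of $\tau_i\bu$ exceeds $2|\bu|$ in absolute value, as does that of $\tau_j\bu$.
\item The new coordinate of $\tau_k\bu$ is less than $v=\max(|u_i|,|u_j|,R)$ in absolute value.
\end{enumerate}
\end{lemma}
\begin{proof}
We have $|\ba\cdot\bu+m|\le0.04u_k^2$ and
$$u_iu_j/u_k=1+(u_i^2+u_j^2-\ba\cdot\bu-m)/u_k^2.$$
Thus $|u_iu_j|\le3.04|u_k|$. Genericity gives the first claim in (1), and the same identity then gives the second. For (2), note that $|u_ju_k+a_i-u_i|\ge99|u_k|$. In (3) the new coordinate is $(u_i^2+u_j^2-a_iu_i-a_ju_j-m)/u_k$, which is at most $v/15+3H<v$ in absolute value.
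\end{proof}

We call $\tau_i\bu$ and $\tau_j\bu$ the \emph{children} of $\bu$. We call $\bu$ a \emph{root} if $\tau_k\bu$ is inner, or equivalently if $|u_i|,|u_j|\le R$. There are finitely many roots. By the lemma, any other outer point is a child of exactly one point, namely $\tau_k\bu$, which has smaller height. So the outer points form a disjoint union of binary trees, one for each root.

Starting from an outer point $\bu$ as above, label $u_i,u_j,u_k$ by $(1,0),(0,1),(1,1)$. On passing to a child, label the new coordinate by the sum of the other two labels. This is the Stern--Brocot tree. So as we run through the descendants of $\bu$, including $\bu$ itself, the label of the largest coordinate runs once through the coprime pairs $(r,s)\in\NN^2$. The descendant labelled $(r,s)$ is $\gamma_{k,r,s}\bu$, where $\gamma_{k,r,s}$ is a word in the involutions which does not depend on $\bu$.

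Put $\ell_i=\log|u_i|$. By Lemma \ref{lem:descent}(1) and induction, the logarithm of the absolute value of a coordinate labelled $(r,s)$ is within $r+s-1$ of $r\ell_i+s\ell_j$. Hence
\begin{equation}\label{eqn:Euclid}
\bigl|\log|\gamma_{k,r,s}\bu|-r\ell_i-s\ell_j\bigr|\le r+s.
\end{equation}
Let $E(\alpha,\beta;L)$ be the number of coprime $(r,s)\in\NN^2$ with $r\alpha+s\beta\le L$. Then
\begin{equation}\label{eqn:E}
E(\alpha,\beta;L)\le\frac{L^2}{2\alpha\beta},\qquad E(\alpha,\beta;L)\sim\frac{3L^2}{\pi^2\alpha\beta}\quad(L\to\infty).
\end{equation}
The number of descendants of $\bu$ of height at most $B$ lies between $E(\ell_i+1,\ell_j+1;\log B)$ and $E(\ell_i-1,\ell_j-1;\log B)$. The next lemma is essentially Zagier's argument \cite{Zag82}.

\begin{lemma}\label{lem:limit}
If $\bt$ is generic then $N_\bt(B)/(\log B)^2$ has a finite limit as $B\to\infty$.
\end{lemma}
\begin{proof}
For any $\nu$, the upper and lower limits lie between the two sums
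$$\frac{3}{\pi^2}\sum_\bu\frac1{(\ell_i\pm1)(\ell_j\pm1)},$$
taken over the $\nu$th generation of descendants of the roots. Fix $K>1$. Only finitely many coordinates of size at most $e^K$ are ever created, and each is inherited by at most two members of a given generation. So the number of terms with $\min(\ell_i,\ell_j)\le K$ is bounded independently of $\nu$. These terms tend to $0$ as $\nu\to\infty$, since $\max(\ell_i,\ell_j)$ is the logarithmic height of the parent. In the other terms the two signs differ by a factor of at most $(K+1)^2/(K-1)^2$. Let $\nu\to\infty$ and then $K\to\infty$.
\end{proof}

Finally let
$$\sT=\{\bxi\in(0,1)^3:\xi_1+\xi_2+\xi_3=2\}.$$
Any two coordinates identify $\sT$ with the Farey triangle $\{\xi_i,\xi_j<1<\xi_i+\xi_j\}$. The measure $d\bxi=d\xi_id\xi_j$, which we also write as $|\cdot|$, does not depend on the choice. The functions $1/(\xi_i\xi_j)$ are integrable on $\sT$.

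\begin{lemma}\label{lem:unfold}
For $L\ge0$ we have $\int_\sT E(\xi_i,\xi_j;L)\,d\bxi=\frac12\max(L^2-1,0)$.
\end{lemma}
\begin{proof}
Let $g$ run through the free monoid generated by the area-preserving maps $(\alpha,\beta)\mapsto(\alpha+\beta,\beta)$ and $(\alpha,\beta)\mapsto(\alpha,\alpha+\beta)$. The coordinate sum of $g(\alpha,\beta)$ is $r\alpha+s\beta$, where $(r,s)$ runs once through the coprime pairs.

Take a positive vector with irrational slope and sum exceeding $1$, and repeatedly subtract the smaller coordinate from the larger. The sum decreases to $0$, and each new sum is the previous maximum. The process therefore visits the Farey triangle exactly once. So the images of this triangle under the maps $g$ tile $\{\alpha,\beta>0,\ \alpha+\beta>1\}$ up to a null set. The integral is the area of the part with $\alpha+\beta\le L$.
\end{proof}

\section{The singular series}\label{sec:series}
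The product $\fS(\bt)$ is at best conditionally convergent. We now show that it can almost always be truncated at a bounded point. For a multiple $Q$ of $n$, put
$$\fS_Q(\bt;\bb)=Q^{-2}\#\{\bu\in\sU_\bt(\ZZ/Q\ZZ):\bu\equiv\bb\bmod n\}.$$

\begin{proposition}\label{prop:series}
Let $n\in\NN$ and $0<\ve<1$. For every sufficiently large $w$ there is an integer $Q$, divisible by $n$ and by all positive integers up to $w$, with the following property. For large $H$, with probability at least $1-\ve$, the surface $U_\bt$ is smooth and for all $\bb\in(\ZZ/n\ZZ)^3$:
\begin{enumerate}
\item $\fS(\bt;\bb)$ converges, is at most $9/\ve$, and is within $\ve$ of $\fS_Q(\bt;\bb)$;
\item $\fS(\bt;\bb)\ge1/(2Q^2)$ if $\bb$ lifts to $\prod_p\sU_\bt(\ZZ_p)$.
\end{enumerate}
\end{proposition}

We first deal with the primes of bad reduction.

\begin{lemma}\label{lem:bad}
Let $U_\bt$ be smooth and let $p$ be odd. Suppose that for neither sign does $p$ divide both $a_3\pm a_1$ and $a_1^2+4(m\pm2a_2-4)$. Then $\sigma_p(\bt)=1+O(1/p)$, with an absolute implied constant.
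\end{lemma}
\begin{proof}
By \eqref{eqn:parabola} the fibres $u_2=\pm2$ are smooth modulo $p$ and have $O(p)$ points, so they contribute $O(1/p)$. Let $y\not\equiv\pm2\bmod p$. By \eqref{eqn:conic} the fibre over $y$ has $p^k(1+O(1/p))$ points modulo $p^k$ if $p\nmid\Delta_\bt(y)$, and $O(p^k\min\{k,v_p(\Delta_\bt(y))\})$ points otherwise. For any $\theta$ integral over $\ZZ_p$ and any integer $j\geq 0$, the set of $y\in\ZZ_p$ with $v_p(y-\theta)>j$ has measure at most $p^{-j-1}$. As $\Delta_\bt$ is a monic quartic, we get $\int_{\ZZ_p}v_p(\Delta_\bt(y))\,dy\le4/(p-1)$, which suffices.
\end{proof}

In the next proof we raise a sum over primes to a high power and then apply duality. This is a standard device in zero-density estimates; compare \cite{DK00}.

\begin{lemma}\label{lem:primes}
Let $\ve>0$. If $w$ is large in terms of $\ve$, and $H$ is large in terms of $w$, then with probability at least $1-\ve$ the series $\sum_{p>w}\lambda_\bt(p)/p$ converges and has absolute value at most $\ve$.
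\end{lemma}
\begin{proof}
Put $P=\exp(H^{1/100})$. We consider three ranges, writing $c,C$ for positive absolute constants.

\emph{The range $w<p\le H$.} For fixed $\ba$, the function $\lambda_\bt(p)$ of $m$ has period $p$. Its mean is $-1/p$, since each $y\ne\pm2$ is a root of $\Delta_\bt$ for exactly one $m\bmod p$. Hence $\EE\,\lambda_\bt(p)\lambda_\bt(p')=1/(pp')+O(pp'/H^2)$ for $p\ne p'$. The sum over this range thus has mean square $O(1/w)+o(1)$.

\emph{The range $H<p\le P$.} Call a pair $\bt,\bt'\in\sF(H)$ \emph{good} if
$$\QQ[\zeta,\zeta']/(F_\bt(\zeta),F_{\bt'}(\zeta'))$$
is a field. This holds for indeterminate parameters, by the remark after \eqref{eqn:octic}. The other pairs therefore form a thin set, and by the large sieve their proportion is $O(H^{-1/2}\log H)$. (See \cite[\S13.1]{Ser97}; the proof applies to any box with all sides at least $H$.)

For a good pair, let $y=\zeta+1/\zeta$ and $y'=\zeta'+1/\zeta'$. Then $K=\QQ(y,y')$ has degree $16$ and $(y^2-4)(y'^2-4)$ is not a square in $K$. Let $\psi$ be the associated quadratic Hecke character. The function $L(s,\psi)$ is entire and has conductor $O(H^C)$. Its coefficient at a prime $p\nmid2D(\bt)D(\bt')$ is $\lambda_\bt(p)\lambda_{\bt'}(p)$.

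Extend $\lambda_\bt$ to a multiplicative function supported on odd squarefree integers. Then $\sum_N\lambda_\bt(N)\lambda_{\bt'}(N)N^{-s}$ is $L(s,\psi)$ times an Euler product which is holomorphic and $O(H^C)$ for $\operatorname{Re}s\ge3/4$. The convexity bound and Perron's formula give
\begin{equation}\label{eqn:Perron}
\sum_{N\le x}\lambda_\bt(N)\lambda_{\bt'}(N)\ll H^Cx^{1-c}.
\end{equation}

Fix an integer $\ell>(C+1)/c$. Let $\Sigma$ be the sum of the numbers $\lambda_\bt(p)/p$ with $H<p\le P$, and let $\Sigma_\ell$ be their $\ell$th elementary symmetric function. Thus $\Sigma_\ell$ is the sum of $\lambda_\bt(N)/N$ over a subset of $(H^\ell,P^\ell]$ which does not depend on $\bt$. Write $|\Sigma_\ell|=\pm\Sigma_\ell$, move the expectation inside the sum over $N$, and apply Cauchy's inequality. This gives
$$(\EE|\Sigma_\ell|)^2\ll(\log P)\,\EE_{\bt,\bt'}\Bigl|\sum_{H^\ell<N\le P^\ell}\frac{\lambda_\bt(N)\lambda_{\bt'}(N)}{N}\Bigr|.$$
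The inner sum is $O(1/H)$ for good pairs, by \eqref{eqn:Perron}, and is always $O((\log P)^{16})$. Hence $\EE|\Sigma_\ell|=o(1)$. The higher power sums of our numbers are $O(1/H)$, so Newton's identities give $\ell!\,\Sigma_\ell=\Sigma^\ell+O((1+|\Sigma|)^\ell/H)$. Therefore $\Sigma\to0$ in probability.

\emph{The range $p>P$.} For almost all $\bt$ the polynomial $F_\bt$ is irreducible. Then for $p\nmid2D(\bt)$ the $\lambda_\bt(p)$ are coefficients of the $L$-function of the quadratic extension $\QQ(\zeta)/\QQ(y)$. The prime number theorem \cite[Thm.~5.13, \S5.10]{IK04} gives
$$\sum_{p\le x}\lambda_\bt(p)\log p\ll x^\beta+H^Cx\exp(-c\sqrt{\log x}),$$
where $\beta$ is a possible exceptional zero. By Stark \cite{Sta74}, a real zero of a Dedekind zeta function of fixed degree which is exceptionally close to $1$ comes from a quadratic subfield. Siegel's theorem then yields $1-\beta\gg H^{-1/200}$. By partial summation, the series over $p>P$ converges and is $o(1)$.
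\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:series}]
We may assume that $D(\bt)\ne0$ and $w>2n$. A prime which violates the hypothesis of Lemma \ref{lem:bad} is then at most $2H$, and it does so with probability $O(1/p^2)$. So outside an event of probability $O(1/w)$, Lemmas \ref{lem:smooth} and \ref{lem:bad} give
$$\log\sigma_p(\bt)=\lambda_\bt(p)/p+O(1/p^2)+O(\mathbf 1_{p\mid D(\bt)}/p)\qquad(p>w).$$
A prime $p\le H$ divides $D(\bt)$ with probability $O(1/p)$, and $D(\bt)$ has $O(1)$ larger prime factors. So the sum of the error terms has expectation $O(1/w+1/H)$. By Lemma \ref{lem:primes}, for large $w$ and $H$ the product $\prod_{p>w}\sigma_p(\bt)$ converges to within $\ve^2/8$ of $1$, with probability at least $1-\ve/4$.

Choose $j$ so that, with probability at least $1-\ve/4$ for large $H$, we have $p^j\nmid D(\bt)$ for all $p\le w$. By Lemma \ref{lem:smooth} over $\QQ_p$ and compactness, there is a $k_0$ such that the congruences $f_\ba\equiv m$, $\nabla f_\ba\equiv0\bmod p^{k_0}$ are insoluble for all such $\bt$ and $p$. By Hensel's lemma the limits defining these $\sigma_p(\bt;\bb)$ stabilise uniformly. So for $Q=\prod_{p\le w}p^k$ with $k$ large we have
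$$\prod_{p\le w}\sigma_p(\bt;\bb)=\fS_Q(\bt;\bb).$$
This is at least $Q^{-2}$ if $\bb$ lifts. Finally $\EE\sum_\bb\fS_Q(\bt;\bb)=1+o(1)$, so this sum is at most $8/\ve$ with probability at least $1-\ve/4$. The proposition follows.
\end{proof}

\section{The circle method}\label{sec:circle}

\subsection{Set-up}
Fix $0<\eta<1$, a class $\bb\in(\ZZ/n\ZZ)^3$, and a smooth function $W\ge0$ with compact support in an open octant of $\RR^3$. Let $X,Y,Z>0$ satisfy
\begin{equation}\label{eqn:XYZ}
XYZ=H^2,\qquad\max(X,Y,Z)\le H^{1-\eta},\qquad\min(Y,Z)\le H^{-\eta}\max(Y,Z).
\end{equation}
Put $\omega(\bu)=W(u_1/X,u_2/Y,u_3/Z)$ if $\bu\equiv\bb\bmod n$, and $\omega(\bu)=0$ otherwise. Define
$$\sN(\bt)=\sum_{\bu\in\sU_\bt(\ZZ)}\omega(\bu),\qquad J(s)=\iint W\Bigl(v_1,v_2,\frac{-s}{v_1v_2}\Bigr)\frac{dv_1dv_2}{|v_1v_2|}.$$

\begin{proposition}\label{prop:variance}
Let $Q$ be a fixed multiple of $n$ and of all positive integers up to $w$. Uniformly for integers $|a_2|,|a_3|\le H$ and for $X,Y,Z$ as in \eqref{eqn:XYZ}, we have
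$$\frac1{H^3}\sum_{|a_1|\le H}\sum_{m\in\ZZ}\bigl|\sN(\bt)-\fS_Q(\bt;\bb)J(m/H^2)\bigr|^2\le C_0\int_{\RR^3}W^2+O_{W,n}(w^{-1/2})+o(1),$$
where $C_0$ is an absolute constant.
\end{proposition}

By symmetry we may assume that $Y\le H^{-\eta}Z$. Each of $X,Y,Z$ is at least $H^{2\eta}$, and the product of any two is at least $H^{1+\eta}$. In this section $(x,y,z)$ runs over a box containing the support of $\omega$, in which the signs are constant and $|x|\asymp X$, $|y|\asymp Y$, $|z|\asymp Z$. For large $H$ the polynomial
$$g_x(y,z)=x^2+y^2+z^2-xyz-a_2y-a_3z$$
satisfies
\begin{equation}\label{eqn:derivatives}
|\partial g_x/\partial y|\asymp XZ,\qquad|\partial g_x/\partial z|\asymp XY
\end{equation}
on this box. The congruence $x^2\equiv4\bmod c$ has $O_\ve(c^\ve)$ roots, so
\begin{equation}\label{eqn:roots}
\#\{x: c\mid x^2-4\}\ll_\ve Xc^{\ve-1}\qquad(c\ll X).
\end{equation}

We fix $\delta>0$ sufficiently small in terms of $\eta$. We write $A\la A'$ if $A\ll H^{C\delta}A'$ with $C$ absolute. This notation absorbs logarithms and divisor functions. Constants implied by $\ll$ may depend on $W$ and $n$, and in terms which save a power of $H$ also on $\eta$, $\delta$ and $Q$.

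\subsection{Two counting lemmas}

\begin{lemma}\label{lem:pairs}
Consider pairs of integer points $(x,y,z)$, $(x,y',z')$ of the box with the same first coordinate.
\begin{enumerate}
\item There are $\la H^{2-\eta}$ pairs of distinct points with $g_x(y,z)=g_x(y',z')$.
\item If $M\ge XY$, there are $\ll MYZ$ pairs with $|g_x(y,z)-g_x(y',z')|\le M$.
\end{enumerate}
\end{lemma}
\begin{proof}
In (1) we have $y\ne y'$, by \eqref{eqn:derivatives}. The equation reads
$$(2z-xy-a_3)^2-(2z'-xy'-a_3)^2=\phi(y)-\phi(y'),$$
where $\phi(y)=(xy+a_3)^2-4y^2+4a_2y$. As $|\phi'|\asymp X^2Y$, the right hand side is non-zero. So each $(x,y,y')$ gives $\la1$ pairs $(z,z')$, and the total is $\la XY^2\le H^{2-\eta}$. In (2), each $(x,y,z,y')$ gives $O(M/(XY))$ values of $z'$, by \eqref{eqn:derivatives}.
\end{proof}

The second lemma is the key estimate. On $\RR^2$ we use the norm and matrices
$$[\bk]=\max\Bigl(\frac{|k_1|}Y,\frac{|k_2|}Z\Bigr),\qquad A_x=\begin{pmatrix}x&-2\\-2&x\end{pmatrix},\qquad A_x'=\begin{pmatrix}x&2\\2&x\end{pmatrix}.$$
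We have $A'_xA_x=(x^2-4)I$. Since $Z/Y=o(X)$, we also have $[A_x\bk]\asymp[A'_x\bk]\asymp X[\bk]$. A non-zero integer vector has norm at least $1/Z$. Let $\nu_x(\alpha)$ be the number of $\bk\in\ZZ^2$ with $[\bk]\ll1$ for which
\begin{equation}\label{eqn:nu}
[\alpha A_x\bk-\bj]\le H^\delta/(YZ)\quad\text{for some }\bj\in\ZZ^2.
\end{equation}

\begin{lemma}\label{lem:key}
For $1\le K\ll X$ we have
$$\sum_{K\le q<2K}\ \sum_{\substack{1\le r\le q\\\gcd(r,q)=1}}\int_{|\beta|\le H^\delta/(XH)}\sum_x\nu_x\Bigl(\frac rq+\beta\Bigr)d\beta\la\frac{K^2}H+\frac KY+1.$$
\end{lemma}
\begin{proof}
Separating $k_1=0$ from $k_1\ne0$, we see that for any $c\in\NN$ and $\rho>0$
\begin{equation}\label{eqn:lattice}
\#\{\bk\ne0:[\bk]\le\rho,\ c\mid xk_1-2k_2\}\ll\rho Y+\rho Z/c+\rho^2YZ/c.
\end{equation}

The vector $\bk=0$ contributes $\la K^2/H$ to the sum in the lemma. Suppose that $\bk\ne0$ satisfies \eqref{eqn:nu} with $\alpha=r/q+\beta$. Put $\bh=A_x\bk$ and $\bs=r\bh-q\bj$, so that $[\bs/q+\beta\bh]\le H^\delta/(YZ)$. Given $q,\bh,\bs$, this confines $\beta$ to an interval of length
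\begin{equation}\label{eqn:length}
\la1/(H^2[\bk]).
\end{equation}
As $YZ\ge H$ and $|\det(\bv,\bv')|\le2YZ[\bv][\bv']$, it also gives
\begin{equation}\label{eqn:s}
[\bs]\la K/H,\qquad|\det(\bs,\bh)|\la KX[\bk].
\end{equation}
We sum \eqref{eqn:length} over all possible $(x,\bk,\bs,q,r)$, in three cases.

\emph{Case 1: $\det(\bs,\bh)\ne0$.} Given $x,\bk,\bs$ there are $\la1$ values of $q$, as $q$ divides this determinant. The congruence $r\bh\equiv\bs\bmod q$ has at most $c=\gcd(q,h_1,h_2)$ solutions, and none unless $c\mid\bs$. Since $A_x'\bh=(x^2-4)\bk$, we can write $c=c_1c_2$ with $c_1\mid x^2-4$ and $c_2\mid\bk$.

Fix $\bs$, and one of the $\la1$ possible pairs $c_1,c_2$. The sum of $c_1$ over the possible $x$ is $\la X$, by \eqref{eqn:roots}. Replacing $\bk$ by $\bk/c_2$ cancels the factor $c_2$ against \eqref{eqn:length}, and preserves the second condition in \eqref{eqn:s}. This case therefore contributes
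$$\la\frac X{H^2}\sum_{0<[\bs]\la K/H}\max_x\sum_{\bk}\frac1{[\bk]},$$
where $0<[\bk]\ll1$ and $|\det(A_x'\bs,\bk)|=|\det(\bs,A_x\bk)|\la KX[\bk]$.

Put $L=K/[\bs]$, so that $H\la L$, and let $1/Z\le\rho\ll1$. Suppose that the first coordinate of $A_x'\bs$ realises its norm, and so has size $\asymp XY[\bs]$. Choosing $k_1$ and then $k_2$, we find that the number of $\bk$ with $[\bk]\le\rho$ is
$$\la(1+\rho Y)(1+\rho L/Y)\la\rho L.$$
Otherwise the same holds with $Z$ in place of $Y$. By dyadic decomposition the sum over $\bk$ is $\la K/[\bs]$. By \eqref{eqn:lattice} with $c=1$ we have $\sum_\bs1/[\bs]\la Z+YZK/H$. The total is $\la K/Y+K^2/H$.

\emph{Case 2: $\det(\bs,\bh)=0$ and $\bs\ne0$.} Let $\gamma=\gcd(h_1,h_2)$. Then $\bs=s\bh/\gamma$ for a non-zero integer $s$, and $q\mid r\gamma-s$. By \eqref{eqn:s},
$$|s|\la\frac{\gamma K}{HX[\bk]}\ll\gamma H^{-\eta}.$$
Thus $|s|<\gamma$ and $r\gamma-s\ne0$. Choosing $r$, then $s$, and then $q$ as a divisor, we get $\la\gamma K^2/(HX[\bk])$ triples. The contribution is
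$$\la\frac{K^2}{H^3X}\sum_x\sum_\bk\frac\gamma{[\bk]^2}.$$
Restricting to primitive $\bk$ costs only a logarithm. For these we have $\gamma\mid x^2-4$ and $\gamma\le Z[\bh]\ll XZ[\bk]$. By \eqref{eqn:lattice}, the terms with a given $x$ and $\gamma$ and with $[\bk]\asymp\rho$ sum to
$$\ll\gamma Y/\rho+Z/\rho+YZ\ll XYZ+Z^2\ll H^2.$$
The total is $\la K^2/H$.

\emph{Case 3: $\bs=0$.} Here $q\mid\bh$. Put $q_2=\gcd(q,k_1,k_2)$, $q_1=q/q_2$ and $\bk'=\bk/q_2$. Then $q_1\mid A_x\bk'$ and $\gcd(q_1,k_1',k_2')=1$, so $q_1\mid x^2-4$. Also $[\bk']\ll1/q_2$, so \eqref{eqn:lattice} gives $\sum_{\bk'}1/[\bk']\la Z+YZ/q$. There are at most $q$ values of $r$. By \eqref{eqn:roots} and \eqref{eqn:length} the contribution is
$$\la\sum_q\sum_{q_1q_2=q}q\cdot\frac X{q_1}\cdot\frac1{H^2q_2}\Bigl(Z+\frac{YZ}q\Bigr)\la\frac KY+1.\qedhere$$
\end{proof}

\subsection{Proof of Proposition \ref{prop:variance}}
By Parseval's identity the sum over $m$ equals $\int_0^1|S-S^*|^2$, where
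$$S(\alpha)=\sum_\bu\omega(\bu)e(\alpha f_\ba(\bu)),\qquad S^*(\alpha)=\sum_m\fS_Q(\bt;\bb)J(m/H^2)e(\alpha m).$$
Let $\mathfrak M\subset\RR/\ZZ$ be the union of the arcs $|\alpha-r/Q|\le H^{\delta-2}$ for $r\bmod Q$, and let $\mathfrak m$ be its complement.

\subsubsection{The major arcs}
Put
$$G(r)=Q^{-3}\sum_{\substack{\bu\bmod Q\\\bu\equiv\bb\bmod n}}e(rf_\ba(\bu)/Q),\qquad I(\theta)=\int_{\RR^3}W(\bv)e(-\theta v_1v_2v_3)\,d\bv.$$
Then $\fS_Q(\bt;\bb)=\sum_{r\bmod Q}G(r)e(-rm/Q)$ and $I(\theta)=\int J(s)e(\theta s)\,ds$. The function $J$ is smooth with compact support. So Poisson summation shows that $S^*\ll H^{-10}$ on $\mathfrak m$, and that on $\mathfrak M$
$$S^*(r/Q+\beta)=H^2G(r)I(H^2\beta)+O(H^{-10}).$$
On $\mathfrak M$ we have $\beta f_\ba(\bu)=-\beta u_1u_2u_3+O(H^{\delta-\eta})$. Splitting $\bu$ into classes modulo $Q$ and comparing with an integral gives the same main term for $S(r/Q+\beta)$, with error $O(H^{2+\delta-\eta})$. Hence $\int_{\mathfrak M}|S-S^*|^2\la H^{2-2\eta}$. It remains to bound $\sum_{a_1}\int_{\mathfrak m}|S|^2$.

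\subsubsection{Separating the fibres}
We have $S(\alpha)=\sum_xe(-\alpha a_1x)T_x(\alpha)$, where
$$T_x(\alpha)=\sum_{y,z}\omega(x,y,z)e(\alpha g_x(y,z)).$$
Put $\Theta(\alpha)=\sum_x|T_x(\alpha)|^2$. Majorise the condition $|a_1|\le H$ by $\Phi(a_1/H)$, where $\Phi\ge0$ is a fixed Schwartz function with $\widehat\Phi$ supported in $[-1,1]$. Expand the square and apply Poisson summation in $a_1$. As $\sum_x|T_xT_{x+d}|\le\Theta$, we obtain
\begin{equation}\label{eqn:separate}
\sum_{|a_1|\le H}\int_{\mathfrak m}|S|^2\le C_0H\sum_{|d|\ll X}I_d,\qquad I_d=\int_{\alpha\in\mathfrak m,\ \|d\alpha\|\le1/H}\Theta(\alpha)\,d\alpha,
\end{equation}
with $C_0$ absolute. By Lemma \ref{lem:pairs}(1),
$$I_0\le\int_0^1\Theta\le H^2\Bigl(\int W^2+o(1)\Bigr).$$
So it suffices to show that $\sum_{d\ne0}I_d\le H^2(O(w^{-1/2})+o(1))$.

First let $0<|d|\le XH^{-\delta}$. Using the Fej\'er kernel, majorise the condition $\|\theta\|\le1/H$ by a non-negative polynomial $\sum_{|j|\le H}c_je(j\theta)$ with $c_j\ll1/H$. Then $HI_d$ is at most a constant times the number of solutions of
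$$g_x(y,z)-g_x(y',z')=dj,\qquad|j|\le H.$$
For each $d$ there are $O(H^2)$ solutions with $j=0$. For $j\ne0$ we sum over $d$, bound the divisor function by $O(H^{\delta/2})$, and use Lemma \ref{lem:pairs}(2) with $M=XH^{1-\delta}$. These $d$ therefore contribute $\ll XH+H^{2-\delta/2}=o(H^2)$.

For the remaining $d$, any $\alpha$ in the range of $I_d$ is within $H^\delta/(XH)$ of a reduced fraction $r/q$ with $q\mid d$. Their contribution is thus at most a constant times
\begin{equation}\label{eqn:arcs}
\sum_{q\ll X}\frac Xq\sum_{\substack{1\le r\le q\\\gcd(r,q)=1}}\int_{\substack{|\beta|\le H^\delta/(XH)\\r/q+\beta\in\mathfrak m}}\Theta\Bigl(\frac rq+\beta\Bigr)d\beta.
\end{equation}

\subsubsection{Small denominators}
Let $q\le H^{\eta/2}$. Apply Poisson summation to $T_x$ in $y$ and $z$ modulo $nq$. By \eqref{eqn:derivatives}, both partial derivatives of $\beta g_x$ are $O(H^{\delta-\eta})$, while $Y,Z\ge H^{2\eta}$. So repeated integration by parts shows that the non-zero frequencies contribute $O(H^{-10})$. The integral at the zero frequency is $\ll YZ/(1+H^2|\beta|)$, on integrating by parts in $z$.

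The accompanying complete sum is a quadratic Gauss sum modulo $q$, with Hessian $rn^2\left(\begin{smallmatrix}2&-x\\-x&2\end{smallmatrix}\right)$. The kernel of this matrix modulo $q$ has size $\ll\gcd(q,x^2-4)$, so the sum is $\ll q\gcd(q,x^2-4)^{1/2}$. Hence
$$T_x(r/q+\beta)\ll\frac{\gcd(q,x^2-4)^{1/2}}q\cdot\frac{YZ}{1+H^2|\beta|}+H^{-10}.$$
By \eqref{eqn:roots} we have $\sum_x\gcd(q,x^2-4)\ll Xq^{1/2}$. Up to a negligible error, the term $q$ of \eqref{eqn:arcs} is therefore
$$\ll H^4q^{-3/2}\int\frac{d\beta}{(1+H^2|\beta|)^2}.$$
If $q\le w$ then $q\mid Q$, so only $|\beta|>H^{\delta-2}$ occurs. The small denominators thus contribute $O(H^2w^{-1/2})+o(H^2)$.

\subsubsection{Large denominators}
Write $y=b_2+ny_1$ and $z=b_3+nz_1$, and expand $|T_x(\alpha)|^2$ as a sum over shifts $(l_1,l_2)$ of $(y_1,z_1)$. Put $\bk=n^2(l_1,l_2)$, so that $[\bk]\ll1$. The differenced phase is linear. The coefficient of $y_1$ is $-\alpha(xk_2-2k_1)$, and that of $z_1$ is $-\alpha(xk_1-2k_2)$. The weights are smooth on the scales $Y$ and $Z$. So the sum over $y_1,z_1$ is always $O(YZ)$, and is $O(H^{-10})$ unless \eqref{eqn:nu} holds. As $\nu_x\ge1$, we conclude that
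$$|T_x(\alpha)|^2\ll YZ\,\nu_x(\alpha).$$
By Lemma \ref{lem:key}, the part of \eqref{eqn:arcs} with $K\le q<2K$ is
$$\la H^2\Bigl(\frac KH+\frac1Y+\frac1K\Bigr).$$
For $H^{\eta/2}\le K\ll X$ this is $\la H^{2-\eta/2}$. Summing over dyadic $K$ gives $o(H^2)$, as $\delta$ is small. This proves the proposition. \qed

\section{Counting integral points}\label{sec:count}
By Lemma \ref{lem:generic} we may assume in this section that $\bt$ is generic and that $|m|\ge H^2/\log H$. All expectations are restricted to such $\bt$.

\subsection{Equidistribution of the inner points}
We begin with a first moment bound.

\begin{lemma}\label{lem:first}
Let $1\le|x|,|y|\le R$. The expected number of $\bu\in\sU_\bt(\ZZ)$ with $(u_i,u_j)=(x,y)$ is $\ll1/\max(|xy|,H)$.
\end{lemma}
\begin{proof}
Fix $\ba$. Each $z=u_k$ determines $m$, and $|m|\le H^2$ forces $z(z-xy-a_k)\ll H^2$. This has $\ll H^2/\max(|xy|,H)$ solutions.
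\end{proof}

A \emph{cell} is a set $\sS\subset\sT$ defined by $(\xi_1,\xi_2)\in I_1\times I_2$, for intervals $I_1,I_2$, whose closure lies in $\sT$ and avoids the line $\xi_2=\xi_3$. Thus there is an $\eta>0$ such that $(X,Y,Z)=(H^{\xi_1},H^{\xi_2},H^{\xi_3})$ satisfies \eqref{eqn:XYZ} for all $\bxi\in\sS$. Let $\sC(\sS)$ be the set of inner points with
$$(\log|u_1|,\log|u_2|)/\log H\in I_1\times I_2.$$
For a finite disjoint union of cells $\sK$, let $\sC(\sK)$ be the corresponding union.

Every inner point has $u_1u_2u_3\ll H^2$. So all coordinates of $\bu\in\sC(\sS)$ are $O(H^{1-\eta})$, and therefore
\begin{equation}\label{eqn:product}
u_1u_2u_3=-m+O(H^{2-\eta}),\qquad\sum_{i=1}^3\log|u_i|=(2+o(1))\log H.
\end{equation}
In particular $|u_iu_j|\ge H^{1+\eta-o(1)}$ for each pair of indices. Hence for large $H$ the points $\tau_1\bu$, $\tau_2\bu$ and $\tau_3\bu$ are all roots.

\begin{proposition}\label{prop:equi}
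For every cell $\sS$ and every $\bb\in(\ZZ/n\ZZ)^3$,
$$\frac{\#\{\bu\in\sC(\sS):\bu\equiv\bb\bmod n\}}{(\log H)^2}-4|\sS|\,\fS(\bt;\bb)\longrightarrow0\quad\text{in probability}.$$
\end{proposition}
\begin{proof}
We fix the signs of $u_1$ and $u_2$, and prove the statement without the factor $4$. Let $0<\ve<1$. Discarding an event of probability $O(\ve)$, we may suppose that $\ve\le|m|/H^2\le1$. We treat the two signs of $m$ separately.

As in \cite{Mis24}, we use a weight which is spread over many scales. Choose a smooth $\psi:\RR\to[0,1]$, with compact support in $(0,2)$ or in $(-2,0)$, which is $1$ on a neighbourhood of the range of $-m/H^2$. Choose a smooth compactly supported $\phi\ge0$ with $\int\phi=1$ and $\int\phi^2\le\ve$. On the appropriate octant put
$$W(\bv)=\phi(\log|v_1|)\phi(\log|v_2|)\psi(v_1v_2v_3).$$
Then $\int W^2\le2\ve^2$ and $J(m/H^2)=1$. Let $\sN_{\bxi}(\bt)$ be the count from \S\ref{sec:circle} with $(X,Y,Z)=(H^{\xi_1},H^{\xi_2},H^{\xi_3})$. Take $w$ large, and $Q$ as in Proposition \ref{prop:series}. For large $H$, Proposition \ref{prop:variance} and Cauchy's inequality give
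$$\EE\Bigl|\int_\sS\sN_{\bxi}(\bt)\,d\bxi-|\sS|\,\fS_Q(\bt;\bb)\Bigr|\ll\ve$$
on our range of $m$, with an absolute implied constant. So outside an event of probability $O(\ve^{1/2})$, the integral is $|\sS|\,\fS(\bt;\bb)+O(\ve^{1/2})$.

Now $(\log H)^2\int_\sS\sN_{\bxi}(\bt)\,d\bxi$ counts each $\bu\equiv\bb\bmod n$ having the chosen signs with the weight
$$\psi\Bigl(\frac{u_1u_2u_3}{H^2}\Bigr)\prod_{i=1}^2\int_{I_i}\phi(\log|u_i|-\xi_i\log H)\log H\,d\xi_i\in[0,1].$$
This weight is supported on inner points. By \eqref{eqn:product} it agrees with the indicator function of $\sC(\sS)$, unless $(\log|u_1|,\log|u_2|)/\log H$ is within $O_\phi(1/\log H)$ of the boundary of $I_1\times I_2$. By Lemma \ref{lem:first} the expected number of such points is $O_\phi(\log H)$. As $\ve$ was arbitrary, we are done.
\end{proof}

We next bound what the cells miss. Some care is needed for the roots, since those with a small coordinate have many descendants.

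\begin{lemma}\label{lem:rest}
Let $\ve>0$, and let $\sK$ be a finite disjoint union of cells with $|\sT\setminus\sK|$ sufficiently small. For large $H$ the following hold with probability at least $1-\ve$.
\begin{enumerate}
\item At most $\ve(\log H)^2$ inner points lie outside $\sC(\sK)$.
\item For all $B\ge1$, the roots which are not of the form $\tau_k\bu$ with $\bu\in\sC(\sK)$ have in total at most $\ve(\log B)^2$ descendants of height at most $B$.
\end{enumerate}
\end{lemma}
\begin{proof}
Let $\kappa=|\sT\setminus\sK|$ and fix $i,j,k$. Choose a compact polygonal set $\sK'$ in the interior of $\sK$ with $|\sT\setminus\sK'|\le2\kappa$. Call $(x,y)$ \emph{covered} if $(\log|x|,\log|y|)/\log H$ lies in the projection of $\sK'$ to the coordinates $\xi_i,\xi_j$. The argument for \eqref{eqn:product} shows that, for large $H$, an inner point with $(u_i,u_j)$ covered lies in $\sC(\sK)$.

Let $\sum'$ run over the uncovered pairs with $100\le|x|,|y|\le R$ and $|xy|\ge H$. Comparison with an integral gives
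\begin{equation}\label{eqn:uncovered}
{\sum}'\frac1{|xy|}\ll(\kappa+o(1))(\log H)^2.
\end{equation}
There are $O(H\log H)$ pairs with $0<|xy|<H$. So by Lemma \ref{lem:first} the expected number of points in (1) is $\ll(\kappa+o(1))(\log H)^2$.

A root with largest coordinate $u_k$ has $|u_i|,|u_j|\le R$ and $|u_iu_j|\ge H$. By \eqref{eqn:Euclid} and \eqref{eqn:E}, it has at most $(\log B)^2/(\ell_i\ell_j)$ descendants of height at most $B$. For the roots in (2) the pair $(u_i,u_j)$ is uncovered. So the expected sum of $1/(\ell_i\ell_j)$ over these roots is
$$\ll{\sum}'\frac1{|xy|\log|x|\log|y|}.$$
Let $0<\theta<1/2$. The terms with $\min(|x|,|y|)\le H^\theta$ contribute
$$\ll\sum_{100\le x\le H^\theta}\frac1{x\log x}\cdot\frac{\log(100x)}{\log H}\ll\theta.$$
By \eqref{eqn:uncovered} the others contribute $\ll(\kappa+o(1))/\theta^2$. Take $\theta=\kappa^{1/3}$ and apply Markov's inequality.
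\end{proof}

\subsection{Proof of Theorem \ref{thm:uniform}}
If $\bb$ does not lift to $\prod_p\sU_\bt(\ZZ_p)$, then $N_\bt(B;\bb)$ and $\fS(\bt;\bb)$ both vanish. Otherwise Proposition \ref{prop:series} bounds $\fS(\bt;\bb)$ above and below by positive constants, outside an event of arbitrarily small probability. So, writing $L=\log B/\log H$, it is enough to show that
\begin{equation}\label{eqn:goal}
\frac{N_\bt(B;\bb)}{(\log H)^2}=\fS(\bt;\bb)V(L)+O\bigl(\ve(1+\fS(\bt;\bb))(1+L)^2\bigr)
\end{equation}
for all $B$ and $\bb$, with probability at least $1-2\ve$ when $H$ is large. Here $\ve>0$ is small and the implied constant is absolute.

Choose $\sK$ as in Lemma \ref{lem:rest}, such that also $\int_{\sT\setminus\sK}d\bxi/(\xi_i\xi_j)\le\ve$ for each pair $i,j$. Subdivide its cells until each $\xi_i$ varies by a factor of at most $1+\ve$ on each cell. By Proposition \ref{prop:equi}, with probability at least $1-2\ve$ the conclusions of Lemma \ref{lem:rest} hold and
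\begin{equation}\label{eqn:cells}
\#\{\bu\in\sC(\sS):\bu\equiv\bb'\bmod n\}=(4\fS(\bt;\bb')+O(\ve))|\sS|(\log H)^2
\end{equation}
for each of the finitely many cells $\sS$ and classes $\bb'$. Fix such a $\bt$. No further probabilistic input is used, which is why the result is uniform in $B$.

By Lemma \ref{lem:rest} we need only count the points $\bu\in\sC(\sK)$ and the points $\gamma_{k,r,s}\tau_k\bu$ obtained from them. These are all distinct. Let $\bu\in\sC(\sS)$ and let $\bxi$ be any point of $\sS$. For large $H$, \eqref{eqn:Euclid} and \eqref{eqn:product} give
$$\frac{\log|\bu|}{\log H}=(1+O(\ve))\max_i\xi_i,\qquad\frac{\log|\gamma_{k,r,s}\tau_k\bu|}{\log H}=(1+O(\ve))(r\xi_i+s\xi_j),$$
uniformly in $r$ and $s$.

The word $\gamma=\gamma_{k,r,s}\tau_k$ permutes $\sU_\bt(\ZZ/q\ZZ)$ for every $q$, compatibly with reduction. Hence $\fS(\bt;\gamma^{-1}\bb)=\fS(\bt;\bb)$. Apply \eqref{eqn:cells} with $\bb'=\gamma^{-1}\bb$, and sum over $\sS,k,r,s$. It follows that the contribution of these outer points to the left hand side of \eqref{eqn:goal} lies between two quantities of the form
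$$(4\fS(\bt;\bb)+O(\ve))\sum_{k=1}^3\int_\sK E(\xi_i,\xi_j;L')\,d\bxi,\qquad L'=(1+O(\ve))L.$$
By \eqref{eqn:E}, replacing $\sK$ by $\sT$ changes each integral by $O(\ve L^2)$. So by Lemma \ref{lem:unfold} this contribution is
$$6\,\fS(\bt;\bb)\max(L^2-1,0),$$
up to an acceptable error. In the same way the points of $\sC(\sK)$ contribute
$$4\,\fS(\bt;\bb)\,\bigl|\{\bxi\in\sT:\max_i\xi_i\le L\}\bigr|.$$
This area is $0$ for $L\le2/3$, is $(3L-2)^2/2$ for $2/3\le L\le1$, and is $1/2$ for $L\ge1$. The two contributions add up to $\fS(\bt;\bb)V(L)$, which proves \eqref{eqn:goal}. \qed

\subsection{Proof of Theorem \ref{thm:constant}}
The product converges for almost all $\bt$ by Proposition \ref{prop:series}, and the limit exists by Lemmas \ref{lem:generic} and \ref{lem:limit}. Now take $n=1$ in Theorem \ref{thm:uniform}, divide by $(\log B)^2$ and let $B\to\infty$. \qed

\subsection{Proof of Theorem \ref{thm:class}}
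Every orbit contains an inner point. If $\bu\in\sC(\sK)$, then $\bu$ together with the descendants of the three roots $\tau_k\bu$ forms a set stable under the involutions. So $\bu$ is the only inner point in its orbit. Hence $h(\bt)$ lies between $\#\sC(\sK)$ and the total number of inner points.

By Proposition \ref{prop:equi} and Lemma \ref{lem:rest}, the difference $h(\bt)/(\log H)^2-4|\sT|\,\fS(\bt)$ tends to $0$ in probability. We have $|\sT|=1/2$ and $\log|m|=(2+o(1))\log H$. As before, Proposition \ref{prop:series} converts this into the stated relative error. \qed

\subsection{Proof of Corollary \ref{cor:HP}}
Apply Theorem \ref{thm:uniform} with $B=H^{2/3+\ve}$, taking the error parameter there small compared with $V(2/3+\ve)>0$. By Proposition \ref{prop:series}, for almost all $\bt$ we have $\fS(\bt;\bb)>0$ for every $\bb$ which lifts to $\prod_p\sU_\bt(\ZZ_p)$. Thus $N_\bt(B;\bb)>0$ for these $\bb$. \qed

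\begin{remark}\label{rem:SA}
The exponent $2/3$ cannot be lowered, since $|m|\ll|\bu|^3+H|\bu|$.

Moreover, strong approximation fails for every generic and everywhere locally soluble $\bt=(a,0,0,m)$ with $a^2+4m\ne0$; compare \cite[\S6]{CTWX20}. Indeed the condition $u_2\equiv u_3\equiv0\bmod p$ is invariant under the involutions. For $p>R$ no inner point satisfies it, and so no integral point does. But $\sU_\bt(\ZZ_p)$ contains a point $(x,0,0)$ for each odd $p$ at which $a^2+4m$ is a non-zero square.
\end{remark}

\end{document}
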